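\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\mf}{\mathfrak}
\newcommand{\p}{\mathfrak p}
\newcommand{\ff}{\mathfrak f}
\newcommand{\nn}{\mathfrak n}
\newcommand{\N}{\mathrm N}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\spn}{spn}

\title[Spinor regular ternary lattices over all totally real fields]{Finiteness of regular and spinor regular ternary quadratic lattices over all totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that only finitely many totally real number fields, of all degrees together, admit a positive definite ternary quadratic lattice that satisfies the local--global principle. Up to scaling there are only finitely many such lattices in total. The same holds for spinor regular lattices, even if a bounded number of exceptional square classes is allowed. This implies Kitaoka's conjecture on universal ternary forms in the non-classical case. The proof is unconditional and effective.
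\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a totally real number field with ring of integers $\OO$. A \emph{ternary lattice} is a finitely generated $\OO$-module $L$ spanning a totally positive definite ternary quadratic space $(V,Q)$ over $K$. We do not assume that $L$ is free or classical. Two lattices are \emph{similar} if they are isometric after scaling $Q$.

The lattice $L$ is \emph{regular} if it represents every element that it represents everywhere locally. It is \emph{spinor regular} if it represents every element represented by its spinor genus $\spn(L)$. Regular lattices and lattices in one-class spinor genera are spinor regular. We define the \emph{defect} of $L$ to be the number of square classes of $K^\times$ that contain an element represented by $\spn(L)$ but not by $L$. Thus spinor regular means defect $0$.

\subsection*{Previous results}
Over $\Q$ there are finitely many similarity classes of regular ternary lattices (Watson \cite{Wa}) and of spinor regular ones (Chan--Earnest \cite{CE}). The candidates were listed by Jagy--Kaplansky--Schiemann \cite{JKS} and by Jagy and Earnest--Haensch \cite{EH1}. Earnest and Haensch \cite{EH2} then completed the classification of one-class spinor genera over $\Q$ in rank at least $3$.

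Over a \emph{fixed} totally real field, Chan and Icaza \cite{CI} proved finiteness for regular ternary lattices, also with a bounded number of exceptions. When the field varies, finiteness has been known for two special kinds of regular ternary lattices.
\begin{itemize}
\item One-class genera exist over only finitely many fields (Pfeuffer \cite{Pf}). The ternary ones occur over exactly $30$ fields (Kirschmer--Lorch \cite{KL}).
\item Kitaoka conjectured that only finitely many fields admit a \emph{universal} ternary form, that is, an integral form representing all totally positive integers. Kala and Yatsyna \cite{KY} proved this in each fixed degree. Kala, Kominers, Oller and Yatsyna \cite{KKOY} recently proved it for classical forms, where the fields are $\Q(\sqrt2)$, $\Q(\sqrt3)$ and $\Q(\sqrt5)$. They record the non-classical case as open.
\end{itemize}
Kala and Park \cite[\S1]{KP} record as open the question whether only finitely many totally real fields admit a regular ternary lattice. He \cite[after Proposition 1.11]{He} conjectures finiteness for the intermediate class of ADC lattices. These are the integral lattices that represent every integer represented by $V$.

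\subsection*{New results}

\begin{thm}\label{main}
Let $k\ge0$. There are only finitely many pairs consisting of a totally real number field $K$ and a similarity class of ternary lattices over $K$ of defect at most $k$. The discriminant of $K$ is bounded by an effectively computable function of $k$.
\end{thm}

Universal lattices and ADC lattices are regular, so the case $k=0$ settles the three problems above.

\begin{cor}
As $K$ runs over all totally real number fields, there are in total only finitely many similarity classes of spinor regular ternary lattices, of regular ternary lattices, and of ternary ADC lattices. Only finitely many totally real fields admit a universal ternary lattice, classical or not, free or not.
\end{cor}

The analogous finiteness of fields fails in rank $8$ \cite{Kim}. We do not compute the bound or list the fields.

\subsection*{Method}
Regularity gives no bound on the mass of the genus, and a regular lattice need not represent any given small element. So we count vectors instead. Let $\delta$ be the root discriminant of $K$. The volume of $L$ predicts too few vectors to represent the elements of size slightly below $(\delta/4\pi)^2$. If $L$ is regular, Poisson summation therefore forces the dual lattice to have many vectors of bounded size. This remains true after every rescaling of the real places with product $1$. We average over these rescalings and count the dual vectors line by line.

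The root discriminant need not grow with the degree $d$. We therefore need counts of lines (Section~\ref{lines}) and of ideals (Section~\ref{ideals}) whose exponential dependence on $d$ has good constants. The argument closes because $2\pi<e^2$ and $\pi<2e^\gamma$, where $\gamma$ is Euler's constant.

Section~\ref{local} follows the ideas of \cite{Wa,CE,CI}. The counting lemmas combine logarithmic energy, as used by Rogers \cite{Ro}, with the averaging idea behind the packing bounds of Blichfeldt and Elias. Small primes enter as in Gallagher's larger sieve. Lemma~\ref{zimmert} is proved by Zimmert's method \cite{Zi}, and Lemma~\ref{remak} by that of Remak and Silverman \cite{Si}.

\subsection*{Notation}
The field $K$ has degree $d$, real embeddings $\sigma$, discriminant $\Delta=\delta^d$, different $\mf d$, unit group $U$ and regulator $R$. For a prime $\p$ we write $q=\N\p$. There are at most $d$ primes of any given norm. The letters $C,c$ denote positive constants that may change from line to line. All constants are effective and depend at most on $k$, unless indicated otherwise. We write
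\[
A\lesssim B\quad\text{if}\quad A\le C_\varepsilon e^{\varepsilon d}B\ \text{ for every }\varepsilon>0 .
\]
By Minkowski's discriminant bound, $C^d\le(2\Delta)^{O(1)}$.

\section{Bounding the lattice in terms of the field}\label{local}

Put $b(x,y)=Q(x+y)-Q(x)-Q(y)$, and let $\nn$ be the fractional ideal generated by $Q(L)$. The numbers $\frac12\det(b(x_i,x_j))$ with $x_1,x_2,x_3\in L$ generate an ideal $\nn^3\ff$. Here $\ff=\ff(L)$ is integral and depends only on the similarity class.

Let $a$ generate $\nn_\p$. Call $L$ \emph{plain} at $\p$ if $b/a$ has rank at least $2$ on $L/\p L$. In that case
\begin{equation}\label{split}
L_\p=J\perp\OO_\p z,
\end{equation}
where $J$ is binary, $b/a$ is unimodular on $J$, and $Q(z)/a$ generates $\ff_\p$. The form $Q/a$ on $J$ is either $xy$ or the norm form of the unramified quadratic extension. So it represents all units.

If $L$ is not plain at $\p$, then $Q/a$ modulo $\p$ is a nonzero multiple of the square of a linear form. For dyadic $\p$ this holds because $b/a$ is alternating modulo $\p$, hence zero, and the residue field is perfect. In particular $\p\mid\ff$.

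We use three consequences.
\begin{itemize}
\item[(P1)] If $L$ is plain at $\p$, then $L_\p$ represents every $\alpha\in\nn_\p$ with $\ord_\p(\alpha/a)$ even.
\item[(P2)] If $\p\nmid\ff$, then $L_\p$ represents every $\alpha\in\nn_\p$.
\item[(P3)] Let $\alpha$ be totally positive and represented by every $L_\p$. If $\ord_\p(\alpha\det V)$ is odd at some plain prime, then $\spn(L)$ represents $\alpha$.
\end{itemize}
Statement (P1) is clear. For (P2), one of $\alpha$ and $\alpha-Q(z)$ generates $\nn_\p$. For (P3) we use the theorem on spinor exceptions \cite{Kn,SP}: if the genus of $L$ represents $\alpha$ but $\spn(L)$ does not, then for every $\p$ the spinor norms of the rotations of $L_\p$ are norms from $K_\p(\sqrt{-\alpha\det V})$. At a plain prime, reflections in vectors of $J$ show that every unit is such a spinor norm. Hence that extension is unramified, and $\ord_\p(\alpha\det V)$ is even.

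\begin{lem}[Watson's transformation]\label{watson}
If $L$ is not plain at $\p$, then $L'=\{x\in L:Q(x)\in\p\nn\}$ is a lattice with $L/L'\cong\OO/\p$. Moreover $\ord_\p\ff(L')<\ord_\p\ff(L)$, and the defect of $L'$ is at most that of $L$.
\end{lem}

\begin{proof}
The set $L'$ is the kernel of a nonzero linear form modulo $\p$. On passing to $L'$, the order of $\nn^3\ff$ rises by $2$ and that of $\nn$ by at least $1$. An element represented by $\spn(L')$ lies in $\p\nn$ and is represented by $\spn(L)$. If $L$ represents it, so does $L'$.
\end{proof}

Repeating this step gives a lattice that is plain at every prime, with no larger defect.

\begin{lem}\label{small}
Let $\mf a$ be a fractional ideal, $\beta\in\mf a$, $\mf m$ an integral ideal, and $S$ a finite set of primes not dividing $\mf m$. There is a totally positive $\alpha\in\beta+\mf a\mf m$ such that $\alpha\mf a^{-1}$ is prime to $S$ and
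\[
1<\N(\alpha\mf a^{-1})\le C^d\,4^{|S|}\Delta\,\N\mf m .
\]
\end{lem}

\begin{proof}
Fix a smooth $\phi\ge0$ supported in $[1,2]$ with integral $1$. By Poisson summation, the sum of $\prod_\sigma\phi(\sigma\alpha/T)$ over a coset of a fractional ideal $\mf j$ equals $T^d(1+E)/(\N\mf j\sqrt\Delta)$, where
\[
|E|\le C^d\sum_{0\ne\xi\in(\mf j\mf d)^{-1}}\prod_\sigma(1+|T\sigma\xi|)^{-3}.
\]
Put $h^d=T^d/(\Delta\,\N\mf j)$. Every nonzero $\xi$ has $\prod|T\sigma\xi|\ge h^d$. So a half-open cube of side $h$ contains at most one point $(T\sigma\xi)_\sigma$. If $h\le1$, tile $\R^d$ by such cubes. If $h>1$, use $\prod(1+|T\sigma\xi|)^{-1}\le h^{-d}$ and tile by unit cubes. In both cases $|E|\le(C/h)^d$, so the sum is $T^d/(\N\mf j\sqrt\Delta)+O(C^d\sqrt\Delta)$.

By inclusion--exclusion, the sum over those $\alpha\in\beta+\mf a\mf m$ with $\alpha\mf a^{-1}$ prime to $S$ is at least
\[
2^{-|S|}\frac{T^d}{\N(\mf a\mf m)\sqrt\Delta}-2^{|S|}C^d\sqrt\Delta .
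\]
This is positive for $T^d=2C^d4^{|S|}\Delta\,\N(\mf a\mf m)$, where we take $C\ge1$.
\end{proof}

\begin{lem}\label{three}
Let $L$ have defect at most $k$, and let $\mf t$ be the product of the primes at which $L$ is not plain. Let $\mf s$ be an integral ideal with $4Q(x)Q(y)-b(x,y)^2\in\nn^2\mf s^2$ for all $x,y\in L$. Then
\[
(\N\ff)^{9/10}\le(2\Delta)^C(\N\mf t)^5(\N\mf s)^{-2}.
\]
\end{lem}

\begin{proof}
Let $\omega$ be the number of prime factors of $\ff$, and put $B=2^{\omega+1}\Delta$.

\emph{Claim.} For every prime $\mf q\nmid\ff$, the lattice $L$ represents an $\alpha$ with $\ord_{\mf q}\alpha$ of prescribed parity and $\N(\alpha\nn^{-1})\le B^C\,\N\mf t\,\N\mf q$.

Lemma~\ref{small} supplies distinct primes $\mf q_0,\dots,\mf q_k$ of norm at most $B^C$ that do not divide $\ff\mf q$. Apply the lemma again with
\[
\mf a=\nn\,\mf q^{\epsilon}\prod_i\mf q_i^{\epsilon_i}\quad(\epsilon,\epsilon_i\in\{0,1\}),\qquad \mf m=\prod_{\p\mid\mf t}\p^{1+\ord_\p4}.
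\]
Let $S$ consist of $\mf q$, the $\mf q_i$, and the plain primes dividing $\ff$. Choose $\beta$ so that, for each $\p\mid\mf t$, it is congruent modulo $\nn_\p\mf m$ to a value of $Q$ on $L_\p$ that generates $\nn_\p$. The resulting $\alpha$ is locally represented, by (P1), (P2) and the local square theorem. Choose $\epsilon$ to give the required parity, and $\epsilon_0$ so that (P3) applies. The choices of $\epsilon_1,\dots,\epsilon_k$ give $2^k>k$ different square classes, so $L$ represents one of these elements. This proves the claim.

Use the claim with both parities at a prime of norm at most $B^C$. This gives independent $x_1,x_2\in L$ whose values $\alpha_i=Q(x_i)$ satisfy $\N(\alpha_i\nn^{-1})\le B^C\N\mf t$. Put $D=4\alpha_1\alpha_2-b(x_1,x_2)^2$ and $E=K(\sqrt{-D})$. The relative discriminant $\mf e$ of $E/K$ divides $4D\nn^{-2}\mf s^{-2}$.

Choose an integral ideal $\mf c$ prime to $\mf e$ on which the character of $E/K$ is $-1$. Lemma~\ref{small}, with $\mf a=\mf c^{-1}$, $\beta=1$ and $\mf m=\mf e$, gives an integral ideal in the same narrow ray class that is prime to $\ff$ and has norm at most $B^C\N\mf e$. It has a prime factor $\mf q$ inert in $E$, and $\N\mf q\le B^C(\N\mf t/\N\mf s)^2$.

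By the claim there is $x_3\in L$ with $\alpha_3=Q(x_3)$, $\ord_{\mf q}(\alpha_3/\alpha_1)$ odd and $\N(\alpha_3\nn^{-1})\le B^C\N\mf t\,\N\mf q$. The plane $Kx_1+Kx_2$ represents only $\alpha_1$ times norms from $E$, so it does not contain $x_3$. Hadamard's inequality now gives
\[
\N\ff\le4^d\,\N(\alpha_1\alpha_2\alpha_3\nn^{-3})\le B^C(\N\mf t)^5(\N\mf s)^{-2}.
\]
Finally $2^{C\omega}\le(2\Delta)^{O(1)}(\N\ff)^{1/10}$, since only $O(d)$ primes have norm below $2^{10C}$.
\end{proof}

\begin{prop}\label{fixed}
\textup{(a)} If $L$ has defect at most $k$ and is plain everywhere, then $\N\ff\le(2\Delta)^C$.

\textup{(b)} Over each $K$ there are only finitely many similarity classes of defect at most $k$.
\end{prop}

\begin{proof}
Part (a) is Lemma~\ref{three} with $\mf t=\mf s=\OO$.

For (b), let $\p$ be an odd prime at which $L$ is not plain. Apply Lemma~\ref{watson} at the other primes to reach a lattice $L'$ with $\mf t=\p$. Continue at $\p$ to reach a lattice $M$ that is plain everywhere. If $\p\mid\ff(M)$, then $q$ is bounded by (a).

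Otherwise write $L'_\p\cong a\langle u_1,u_2\varpi^i,u_3\varpi^j\rangle$, with units $u_1,u_2,u_3$, a uniformizer $\varpi$, and $i,j\ge1$. Each step at $\p$ multiplies one basis vector by $\varpi$, and the three orders end up equal. So $i$ and $j$ are even. Then $\p^4\mid\ff(L')$, and we may take $\mf s=\p$ in Lemma~\ref{three}. This gives $q^{3.6}\le(2\Delta)^Cq^3$, so $q$ is again bounded.

Thus $\N\mf t$ is bounded for $L$ itself, and by Lemma~\ref{three} so is $\N\ff(L)$. After scaling, $\nn$ lies in a fixed set of representatives of the narrow ideal classes. This leaves finitely many volumes and finitely many spaces $V$. By reduction theory \cite[103:4]{OM} there are finitely many classes.
\end{proof}

It remains to bound $\Delta$.

\section{Counting lines}\label{lines}

Let $\Lambda$ be an $\OO$-lattice with a Euclidean norm $|\cdot|_\sigma$ on each real completion. The \emph{height} of a sublattice $\bigoplus_{i\le j}\mf a_ix_i$ is
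\[
H=\prod_i\N\mf a_i\prod_\sigma|x_1\wedge\dots\wedge x_j|_\sigma .
\]
For a $K$-subspace $W$ put $H(W)=H(W\cap\Lambda)$. If $\ell\subset W$ is a line and the quotient by $\ell$ carries the quotient norms, then $H(W/\ell)=H(W)/H(\ell)$. Two distinct lines making angles $\theta_\sigma\in(0,\pi/2]$ satisfy
\begin{equation}\label{sine}
H(\ell+\ell')\le H(\ell)H(\ell')\prod_\sigma\sin\theta_\sigma .
\end{equation}
For $n$ lines through the origin of $\R^2$, Hadamard's inequality for the Vandermonde determinant shows that
\begin{equation}\label{vdm}
\text{the geometric mean of }2\sin\theta\text{ over all pairs is at most }n^{1/(n-1)}.
\end{equation}

\begin{lem}\label{rank2}
If $\Lambda$ has rank $2$, then
$\#\{\ell:H(\ell)\le h\}\lesssim1+\dfrac{h^2}{2^dH(\Lambda)}$.
\end{lem}

\begin{proof}
Put $B=2^dH(\Lambda)/(d+1)$. By \eqref{sine} and \eqref{vdm} with $n=d+1$, at most $d$ lines have $H(\ell)^2<B$. This remains true if each norm is changed by an element of $\mathrm{SL}_2(\R)$. At each place, independently, apply a uniformly random rotation followed by $A=\operatorname{diag}(\lambda,\lambda^{-1})$. For a fixed line this multiplies $H(\ell)^2$ by $e^{-S}$, where $S=-2\sum_\sigma\log|Av_\sigma|$ and the $v_\sigma$ are independent uniform unit vectors.

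The map $v\mapsto Av/|Av|$ of the circle has Jacobian $|Av|^{-2}$. Hence, for $t\ge0$,
\[
\Pr(S>t)=\mathbb E\big[e^{-S'}\mathbf 1_{S'>t}\big],\qquad S'=2\sum_\sigma\log|A^{-1}v_\sigma| .
\]
For $v=(\cos\theta,\sin\theta)$ we have $|A^{-1}v|=\frac12(\lambda+\lambda^{-1})\,|1-ue^{2i\theta}|$, where $u=(\lambda^2-1)/(\lambda^2+1)$. So each summand of $S'$ has mean $2\log\frac12(\lambda+\lambda^{-1})$ and variance $2\sum_{j\ge1}u^{2j}/j^2<4$. Choose $\lambda$ so that $\mathbb ES'=t+4\sqrt d$. Chebyshev's inequality gives $\Pr(S>t)\ge\frac34e^{-t-8\sqrt d}$.

A line with $H(\ell)^2\le Be^t$ therefore falls below $B$ with at least this probability. So there are at most $\frac43d\,e^{t+8\sqrt d}$ such lines.
\end{proof}

\begin{lem}\label{rank3}
If $\Lambda$ has rank $3$ and every plane has height at least $A$, then
\[
\#\{\ell:H(\ell)\le h\}\lesssim1+\frac{h^2}{2^dA}+\Big(\frac2{e^2}\Big)^d\frac{h^3}{H(\Lambda)} .
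\]
\end{lem}

\begin{proof}
Unit vectors $v_1,\dots,v_n\in\R^3$ satisfy $n^{-2}\sum_{i,i'}\langle v_i,v_{i'}\rangle^{2j}\ge1/(2j+1)$. Indeed, the norm of the tensor $n^{-1}\sum_iv_i^{\otimes2j}$ is at least the norm of its average over rotations. So the mean of $\cos^{2j}\theta$ over pairs $i\ne i'$ is at least $1/(2j+1)-1/n$. We also have
\[
\log\sin\theta=-\sum_{j\ge1}\frac{\cos^{2j}\theta}{2j},\qquad\sum_{j\ge1}\frac1{2j(2j+1)}=1-\log2 .
\]
Keeping the terms $j\le n$, we see that the mean of $\log\sin\theta$ is at most $\log(2/e)+O(n^{-1}\log n)$.

Thus among any $d+1$ lines there are two with $\prod_\sigma\sin\theta_\sigma\le(2d)^C(2/e)^d$. Call such lines \emph{close}. Among the lines of height at most $h$, a maximal family with no close pair has at most $d$ members. It therefore suffices to count the lines close to one line $\ell_0$ of height $H_0\le h$.

By \eqref{sine}, each of them lies in a plane $W\supset\ell_0$ of height at most $A_1=(2d)^C(2/e)^dH_0h$. Lemma~\ref{rank2}, applied to the quotient by $\ell_0$, shows that the number of planes $W\supset\ell_0$ with $H(W)\le t$ is $\lesssim1+t^2/(2^dH_0H(\Lambda))$. Now apply Lemma~\ref{rank2} in each plane and use partial summation. The number of lines is
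\[
\lesssim\sum_{H(W)\le A_1}\Big(1+\frac{h^2}{2^dH(W)}\Big)
\lesssim1+\frac{A_1^2}{2^dH_0H(\Lambda)}+\frac{h^2}{2^d}\Big(\frac1A+\frac{A_1}{2^dH_0H(\Lambda)}\Big).
\]
The lemma follows, because $H_0\le h$ and $1/(2e)<2/e^2$.
\end{proof}

\section{Counting ideals}\label{ideals}

For an ideal class $\CC$ let $\zeta_\CC(s)=\sum(\N\mf c)^{-s}$, summed over the integral ideals $\mf c\in\CC$. From now on put
\[
\eta=\tfrac14d^{-1/4},\qquad Z=R^{-1}\max_\CC\zeta_\CC(1+\eta).
\]
Since $\zeta_K(1+\eta)\le(1+1/\eta)^d\le(5d)^d$, we have
\begin{equation}\label{Ztriv}
1/R\le Z\le(5d)^d/R .
\end{equation}

\begin{lem}\label{zimmert}
$Z\lesssim(2e^\gamma)^{-d}$.
\end{lem}

\begin{proof}
Put $s_0=1+\eta$ and $s_1=1+2\eta$. For $x>0$ define
\[
I(c)=\frac1{2\pi i}\int_{\operatorname{Re}s=c}\Psi(s)^d\zeta_\CC(s)\,\frac{(1-s)\,x^{-s}}{(s_0-s)(2s_1-s)^2}\,ds,
\qquad\Psi(s)=\frac{\Gamma(s/2)}{\Gamma(s_1-s/2)} .
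\]
Recall that $(\Delta/\pi^d)^{s/2}\Gamma(s/2)^d\zeta_\CC(s)$ is invariant under $(s,\CC)\mapsto(1-s,\mf d\CC^{-1})$. Its only poles are simple poles at $0$ and $1$, and its residue at $0$ is $-2^{d-1}R$.

We first show that $I(-1)\ge0$. Put $u=1-s$, $a=s_1-\frac12$ and $m(u)=\Gamma(u/2)/\Gamma(u/2+a)$. Apply the functional equation and expand the Dirichlet series. This writes $I(-1)$ as a positive combination of values of the inverse Mellin transform of
\[
m(u)^{d-1}\cdot m(u+2)\cdot\frac1{u+\eta}\cdot\frac1{u+2a}.
\]
Each factor is the Mellin transform of a nonnegative function on $(0,1)$; for $m$ this is the beta integral. So $I(-1)\ge0$.

On $\operatorname{Re}s=s_1$ we have $|\Psi(s)|=1$ and $|1-s|\le2|s_0-s|$. Hence $|I(s_1)|\le\zeta_\CC(s_0)x^{-s_1}$. The function $\Psi^d\zeta_\CC$ is bounded on both lines, so the Phragm\'en--Lindel\"of principle allows us to move the contour. The poles at $0$ and $s_0$ give
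\[
\frac\eta4\,\Psi(s_0)^d\zeta_\CC(s_0)x^{-s_0}\le\frac{2^dR}{\Gamma(s_1)^d}+\zeta_\CC(s_0)x^{-s_1}.
\]
Choose $x^\eta=8\eta^{-1}\Psi(s_0)^{-d}$. Then $\zeta_\CC(s_0)\le2^dR\,x^{s_1}\Gamma(s_1)^{-d}$. Since $(\Gamma'/\Gamma)(\frac12)=-\log(4e^\gamma)$, we have
\[
\log x=-d\log(4e^\gamma)+O(\eta d)+\eta^{-1}\log(8/\eta),
\]
and the lemma follows.
\end{proof}

We need a better bound when $K$ has many small primes. Put
\[
Y=e^{\sqrt d},\qquad P^d=\prod_{\p:\ q\le Y}q^{1/(q-1)},\qquad
g(y)=\begin{cases}y,&0<y\le2,\\1+\log_2y,&y\ge2.\end{cases}
\]
Then $0\le\log P\ll d$, and $g$ is increasing and concave. For an integer $m\ge0$ put $y_m=Pe^{-m/d}$. Let $a_\CC(m)$ be the number of integral ideals $\mf c\in\CC$ with $e^m\le\N\mf c<e^{m+1}$.

\begin{lem}\label{idealcount}
For $d$ larger than an absolute constant, $a_\CC(m)\lesssim R\,(\pi g(y_m))^{-d}$, uniformly in $m$ and $\CC$.
\end{lem}

\begin{proof}
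Take $\mf a\in\CC^{-1}$, and put $x_\sigma=\sigma(x)(\N\mf a)^{-1/d}$ for $x\in\mf a$. We must count the $x\in\mf a$ modulo $U$ with $e^m\le\prod|x_\sigma|<e^{m+1}$.

\emph{Step 1: regions containing few points.}
Take $n=\lceil Y^2\rceil$ distinct elements of $\mf a$. By Cauchy--Schwarz, the proportion of pairs that are congruent modulo $\p^j\mf a$ is at least $q^{-j}-1/n$. Summing over $j\le\log_2n$, we find that the mean of $\ord_\p((x-x')\mf a^{-1})$ is at least $1/(q-1)-O(n^{-1}\log n)$. Since $\sum_{q\le Y}\log q\le dY\log Y$, the geometric mean of $\prod_\sigma|x_\sigma-x'_\sigma|$ over all pairs is $\gg P^d$.

For real $x,x'$ and $\operatorname{Im}z>0$ we have $|x-x'|\operatorname{Im}z=|x-z|\,|x'-z|\sin\theta$, where $\theta$ is the angle between $x-z$ and $x'-z$. Combining this with \eqref{vdm} gives an absolute constant $c_0>0$ with the following property. For any points $z_\sigma$ of the upper half-plane, fewer than $n$ elements $x\in\mf a$ satisfy
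\begin{equation}\label{cell}
\prod_\sigma\frac{|x_\sigma-z_\sigma|^2}{\operatorname{Im}z_\sigma}\le c_0(2P)^d .
\end{equation}

\emph{Step 2: their volume.}
For $0<\vartheta\le\pi/2$ and $u\in\R^\times$ put
\[
W(u)=\frac{|u-e^{i\vartheta}|^2}{|u|\sin\vartheta}.
\]
Give $(\R^\times)^d$ the measure $\prod du_\sigma/|u_\sigma|$. Let $y>0$ and $\kappa=\kappa(y)=\max(1,g(y)/2)$. We claim that for a suitable $\vartheta$ there is a set $\Omega$ of measure $\gtrsim(2\pi g(y))^d$ on which
\begin{equation}\label{omega}
\Big|\sum_\sigma\log|u_\sigma|\Big|\le C\kappa\sqrt d,\qquad\prod_\sigma W(u_\sigma)\le(2y)^de^{C\kappa\sqrt d}.
\end{equation}

If $y\le2$, take $\sin\vartheta=y/2$. The Cauchy distribution $du/(\pi|u|W(u))$ is the law of $u=\cos(\vartheta-\beta)/\cos\beta$ for $\beta$ uniform in $(-\pi/2,\pi/2)$. In this parameter $W=\sin\vartheta/|\cos\beta\cos(\vartheta-\beta)|$. So $\log|u|$ has mean $0$, $\log W$ has mean $\log 2y$, and both variances are bounded independently of $\vartheta$. Let $\Omega$ be the set on which $\sum\log|u_\sigma|$ and $\sum\log W(u_\sigma)$ are within $C\sqrt d$ of their means. By Chebyshev's inequality it has probability at least $\frac12$. Hence its measure is at least $\frac12(2\pi y)^de^{-C\sqrt d}$.

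If $y>2$, start from the set for $y=2$, where $W(u)=|u|+|u|^{-1}$. Apply $u\mapsto\operatorname{sgn}(u)|u|^\kappa$ in each coordinate. This multiplies the measure by $\kappa^d$. As $W(|u|^\kappa)\le W(u)^\kappa$ and $4^\kappa=2y$, the claim follows.

\emph{Step 3: averaging.}
Take $y=y_m\exp(-C'\kappa(y_m)/\sqrt d)$, with $C'$ so large that the second bound in \eqref{omega} is at most $c_0(2y_m)^d/e$. The derivative of $g$ with respect to $\log y$ is at most $\min(g,2)=g/\kappa$. So $g(y)\ge(1-C'/\sqrt d)\,g(y_m)$.

For $t\in(\R^\times)^d$ put $z_\sigma=t_\sigma\cos\vartheta+i|t_\sigma|\sin\vartheta$. The left side of \eqref{cell} is then $\prod|x_\sigma|W(x_\sigma/t_\sigma)$. So for each $t$, fewer than $n$ elements $x$ in our norm range have $(x_\sigma/t_\sigma)_\sigma\in\Omega$. Integrate this over $t\in(\R^\times)^d/U$. Only those $t$ with $\log\prod|t_\sigma|$ in an interval of length $1+2C\kappa\sqrt d$ contribute. Hence
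\[
a_\CC(m)\operatorname{vol}(\Omega)\le n\,2^{d-1}R\,(1+2C\kappa\sqrt d).
\]
Since $n\lesssim1$ and $\kappa\ll d$, the lemma follows.
\end{proof}

\begin{cor}\label{ZG}
Put $G=\max(g(P),1.13)$. For large $d$,
\[
1/R\le Z\lesssim(\pi G)^{-d}\qquad\text{and}\qquad\Delta\gtrsim(2\pi P)^{2d}.
\]
\end{cor}

\begin{proof}
By concavity $g(y_m)^d\ge e^{-m}g(P)^d$. Summing $a_\CC(m)e^{-m(1+\eta)}$ over $m$ gives $Z\lesssim(\pi g(P))^{-d}$. Lemma~\ref{zimmert} gives the other bound on $Z$, as $2e^\gamma>1.13\pi$. For the discriminant, let $m\to\infty$ in Lemma~\ref{idealcount} and use $a_\CC(m)\sim(e-1)e^m2^{d-1}R/\sqrt\Delta$.
\end{proof}

For very large $\delta$ a cruder estimate will suffice.

\begin{lem}\label{remak}
If $d\ge2$ and $\log\delta\ge4d$, then $R^{1/d}\gg d^{-2}(\log\delta)^{1/3}$.
\end{lem}

\begin{proof}
Let $\lambda_1\le\dots\le\lambda_{d-1}$ be the successive minima of the logarithmic unit lattice in the maximum norm, attained at units $u_i$. Minkowski's second theorem gives $\prod\lambda_i\le d^dR$. Since $|\N(u_1^2-1)|\ge1$, some conjugate of $u_1^2$ is at least $2$. So $\lambda_1>1/3$.

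Let $j=\lceil d/2\rceil$. A proper subfield has unit rank less than $j$, so $u_1,\dots,u_j$ generate $K$. Their monomials of degree less than $d$ therefore span $K$ over $\Q$. By Hadamard's inequality, $\sqrt\Delta\le(\sqrt d\,e^{d\lambda_j})^d$. Thus $\lambda_j\ge(\log\delta)/(4d)\ge1$. The same bound holds for the last $d-j\ge d/3$ minima, which proves the lemma.
\end{proof}

\section{The main inequality}

In this section $L$ is plain at every prime and has defect at most $k$. Put $f=(\N\ff)^{1/d}$ and $\nu=(\N\nn)^{1/d}$.

\subsection*{A sieve}
For an integral ideal $\mf c$, put $\chi(\mf c)=1$ if at every $\p\mid\ff$ either $\ord_\p\mf c=0$, or $q=2$ and $\ord_\p\mf c=2$. Otherwise put $\chi(\mf c)=0$. Call $\alpha\in\nn$ \emph{admissible} if it is totally positive and $\chi(\alpha\nn^{-1})=1$. By (P1) and (P2), admissible elements are locally represented.

Let $\mf g=\prod_{\p\mid\ff}\p^{e_\p}$, where $e_\p=3$ if $q=2$ and $e_\p=1$ otherwise. Let $\tau$ be the number of divisors of $\mf g$. Then $\chi(\mf c)$ is the sum of the Liouville function over the common divisors $\mf b$ of $\mf c$ and $\mf g$. The corresponding density is
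\[
r^d=\prod_{\p\mid\ff}\rho_\p,\qquad\rho_\p=\begin{cases}5/8,&q=2,\\1-1/q,&q>2.\end{cases}
\]
Note that $\N\mf g\le(4f)^d$ and $\tau\le(2f)^d$. We set
\[
\mu=0.98\,r,\qquad X=\frac{\mu^2f\delta^2}{4\pi^3},\qquad D=\sum_{\mf b}\frac{\chi(\mf b^2)}{(\N\mf b)^{1+\eta}}\le(5d)^d .
\]

\subsection*{Averaging}
Let $\T=\{t\in\R_{>0}^d:\prod t_\sigma=1\}$, with the measure $dt$ given by $\prod dt_\sigma/t_\sigma$ over any $d-1$ coordinates. The quotient $\T/U^2$ has volume $2^{d-1}R$. We write $\langle\,\cdot\,\rangle$ for the mean over this quotient.

For a positive decreasing function $F$ on $(0,\infty)$ put $\Phi_F(y)=\int_\T\prod_\sigma F(y^{1/d}t_\sigma)\,dt$. This function is decreasing, and its Mellin transform is the $d$-th power of that of $F$. Hence
\begin{equation}\label{mellin}
\Phi_F(y)\le s\,y^{-s}\Big(\int_0^\infty F(u)u^{s-1}\,du\Big)^d\qquad(s>0).
\end{equation}
For $F(u)=e^{-u}$ we write simply $\Phi$. The integral in \eqref{mellin} is then $\Gamma(s)$.

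We estimate in two ways the mean of
\[
\Theta(t)=\sum_{v\in L}\exp\Big(-\sum_\sigma\frac{t_\sigma\,\sigma Q(v)}{X\nu}\Big).
\]

\subsection*{The upper bound}
Let $L^\#=\{w\in V:b(w,L)\subset\mf d^{-1}\}$, with the norms $|w|_\sigma^2=2f\nu\delta^2\,\sigma b(w,w)$. The covolume of $L$ for the inner product $\operatorname{Tr}b$ is $(2f\nu^3\delta^3)^{d/2}$. Poisson summation gives
\[
\Theta(t)=\frac{(\mu X)^d}{\sqrt\Delta}\sum_{w\in L^\#}\exp\Big(-\frac{\mu^2}{4\pi}\sum_\sigma\frac{|w|_\sigma^2}{t_\sigma}\Big).
\]
Modulo $U$, the nonzero vectors of $L^\#$ on a line $\ell$ correspond to the integral ideals $\mf c$ of one class $\CC_\ell$, and $\prod|w|_\sigma=H(\ell)\N\mf c$. Unfolding the mean gives
\begin{equation}\label{upper}
\langle\Theta\rangle=\frac{(\mu X)^d}{\sqrt\Delta}\Big(1+\sum_\ell\Theta_\ell\Big),\qquad
\Theta_\ell=\frac4{2^dR}\sum_{\mf c\in\CC_\ell}\Phi\Big(\Big(\frac{\mu^2}{4\pi}\Big)^dH(\ell)^2(\N\mf c)^2\Big).
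\end{equation}
Apply \eqref{mellin} with $s=(j+\eta)/2$ for $j=1,2,3$. We obtain
\begin{equation}\label{oneline}
\Theta_\ell\lesssim r^{-\eta d}Z\,\Big(\frac{c_j}{\mu^j}\Big)^dH(\ell)^{-j-\eta},\qquad(c_1,c_2,c_3)=(\pi,\,2\pi,\,2\pi^2).
\end{equation}

\begin{lem}\label{dual}
Every line satisfies $H(\ell)\ge1$, and
\[
\sum_\ell\Theta_\ell\lesssim\max_\ell\Theta_\ell+r^{-\eta d}Z\left[\Big(\frac\pi{2\mu^2\sqrt f}\Big)^d+\Big(\frac{2\pi^2}{e^2\mu^3f}\Big)^d\right].
\]
\end{lem}

\begin{proof}
In \eqref{split}, let $A$ be the Gram matrix of $b/a$ on $J$. It is unimodular with diagonal entries in $2\OO_\p$. Put $u=Q(z)/a$, a generator of $\ff_\p$. The form $2b$ on $L^\#_\p$ has Gram matrix $2A\perp\langle u^{-1}\rangle$, multiplied by a generator of $(\nn\mf d^2)_\p^{-1}$.

The values of $2A\perp\langle u^{-1}\rangle$ lie in $\ff_\p^{-1}$. Its second exterior power is $\langle4\det A\rangle\perp2u^{-1}A$, with values in $4\ff_\p^{-1}$. Its determinant generates $4\ff_\p^{-1}$. With our normalization, lines $\ell$ and planes $W$ therefore satisfy
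\[
H(\ell)\ge1,\qquad H(W)\ge(2\sqrt f)^d,\qquad H(L^\#)=(2f)^d .
\]
By Lemma~\ref{rank3}, the number of lines of height at most $h$ is at most $\frac13M(1+h^2/A_2+h^3/A_3)$. Here $1\le M\lesssim1$, $A_2=(4\sqrt f)^d$ and $A_3=(e^2f)^d$.

Order the lines by height. For the $i$-th line, either $i\le M$, or $H(\ell)^j\ge iA_j/M$ for some $j\in\{2,3\}$. In the latter case $H(\ell)^{-j-\eta}\le M^2A_j^{-1}i^{-1-\eta/3}$. Use \eqref{oneline} with this $j$ and sum over $i$.
\end{proof}

\subsection*{The lower bound}

\begin{prop}\label{ineq}
We have
\begin{equation}\label{key}
1.004^d\,(1-E_1-E_2)\le1+\sum_\ell\Theta_\ell ,
\end{equation}
where $E_1,E_2\ge0$ satisfy
\[
E_1\lesssim r^{-2\eta d}Z\,\tau\Big(\frac{5.6\cdot2\pi^2}{\mu^2rf\delta}\Big)^d,\qquad
E_2\lesssim\frac DR\Big(\frac{2\pi^2(f\delta)^\eta}{\mu^2\sqrt{f\delta}}\Big)^d .
\]
\end{prop}

\begin{proof}
Let $\phi(u)=e^{-u}-e^{-64u}$ for $u>0$, and $\phi(u)=0$ otherwise. Its transform $\hat\phi(y)=\int\phi(u)e^{-iuy}du$ satisfies $\hat\phi(0)=\frac{63}{64}$ and
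\[
|\hat\phi(y)|=\tfrac{63}{64}F(|y|),\qquad F(y)=(1+y^2)^{-1/2}(1+y^2/64^2)^{-1/2}.
\]
The substitution $y\mapsto64/y$ shows that $\int_0^\infty F=2\int_0^8F\le2\operatorname{arsinh}8<5.6$.

Give $\alpha$ the weight $\prod_\sigma\phi(t_\sigma\sigma\alpha/(X\nu))$. Then $\Theta(t)$ is at least the total weight of the admissible elements represented by $L$. Put $\mathcal M=(\frac{63}{64}rX)^d/\sqrt\Delta$.

\emph{All admissible elements.}
For $\mf b\mid\mf g$, Poisson summation shows that the total weight of $\nn\mf b$ is
\[
\frac{X^d}{\N\mf b\sqrt\Delta}\sum_{\xi\in(\nn\mf b\mf d)^{-1}}\prod_\sigma\hat\phi\big(2\pi X\nu\,\sigma\xi/t_\sigma\big).
\]
Summed over $\mf b$ with the Liouville signs, the terms $\xi=0$ give $\mathcal M$.

Put $h=2\pi X/\delta=\mu^2f\delta/(2\pi^2)$. For $\xi\ne0$, the ideal $\mf c=\xi\nn\mf b\mf d$ is integral and lies in a class depending only on $\mf b$. We have $\prod|2\pi X\nu\,\sigma\xi|=h^d\N\mf c/\N\mf b$, and each $\mf c$ arises from $2^d$ orbits of $U^2$. So the mean of the sum over $\xi\ne0$ is in absolute value at most
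\[
\Big(\frac{63}{64}\Big)^d\frac2R\sum_{\mf c}\Phi_F\Big(\frac{h^d\,\N\mf c}{\N\mf b}\Big)
\lesssim\Big(\frac{63}{64}\Big)^dZ\,5.6^d\Big(\frac{\N\mf b}{h^d}\Big)^{1+\eta},
\]
by \eqref{mellin} with $s=1+\eta$. Moreover $(\N\mf b/h^d)^\eta\le(8\pi^2/\mu^2)^{\eta d}\lesssim r^{-2\eta d}$. Summing over the $\tau$ divisors $\mf b$, we find that the admissible elements have mean total weight at least $\mathcal M(1-E_1)$, with $E_1$ as stated.

\emph{Admissible elements not represented by $L$.}
By (P3), such an $\alpha$ either lies in one of $k$ square classes or has $\ord_\p(\alpha\det V)$ even for all $\p$. Hence $\alpha\nn^{-1}=\mf c_0\mf b^2$, where $\mf c_0$ is one of at most $k+1$ squarefree integral ideals. Admissibility forces $\mf c_0$ to be prime to $\ff$, and so $\chi(\mf b^2)=1$. An ideal has at most $2^{d-1}$ totally positive generators modulo $U^2$. So the mean total weight of these $\alpha$ is at most
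\[
\frac{k+1}R\sum_{\mf b}\chi(\mf b^2)\,\Phi\Big(\frac{(\N\mf b)^2}{X^d}\Big)\le\frac{(k+1)D}R\,\pi^{d/2}X^{(1+\eta)d/2},
\]
by \eqref{mellin} with $s=(1+\eta)/2$. Since $\mathcal M\ge(\mu X)^d/\sqrt\Delta$ and $X\le(f\delta)^2$, this is $\mathcal ME_2$ with $E_2$ as stated.

Thus $\langle\Theta\rangle\ge\mathcal M(1-E_1-E_2)$. Compare this with \eqref{upper} and use $\frac{63}{64}>1.004\cdot0.98$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Suppose that $K\ne\Q$ admits a ternary lattice of defect at most $k$. By Proposition~\ref{fixed}(b) and Hermite's theorem, it suffices to bound $\Delta$. By Lemma~\ref{watson} we may assume that the lattice is plain everywhere. We keep the notation of the previous section.

By Proposition~\ref{fixed}(a), $\ff$ has $O(\log2\Delta)$ prime factors. Those of norm above $\log16\Delta$ contribute a bounded factor to $r^{-d}$. Mertens' theorem, applied to the others, gives
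\begin{equation}\label{mertens}
r^{-1}\ll\log\log16\Delta .
\end{equation}

\subsection*{Step 1: the discriminant is bounded in terms of the degree}
Suppose that $\lambda=\log\delta\ge d^A$, where $A$ is a large constant. Then $r^{-1}\ll\log\lambda$. Use \eqref{Ztriv}, the bounds $\tau\le(2f)^d$ and $D\le(5d)^d$, Lemma~\ref{dual}, and \eqref{oneline} with $j=1$. They show that each of $E_1$, $E_2$ and $\sum\Theta_\ell$ is at most $(Cd\,r^{-4})^d/R$. By Lemma~\ref{remak} this is at most
\[
\big(Cd^3(\log\lambda)^4\lambda^{-1/3}\big)^d .
\]
Since $d\le\lambda^{1/A}$ and $\lambda\ge2^A$, this is less than $10^{-3}$ when $A$ is large enough. That contradicts \eqref{key}. Hence
\begin{equation}\label{poly}
\log\delta\le d^A
\end{equation}
for a constant $A$. It remains to show that \eqref{key} fails for all large $d$. Below, $o(1)$ refers to $d\to\infty$.

\subsection*{Step 2: local factors}
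By \eqref{mertens} and \eqref{poly}, we have $r^{-1}\ll\log d$. So $r^{-\eta d}\lesssim1$. The ideal $\ff$ has $O(d^{A+1})$ prime factors, so those of norm above $Y$ contribute $1-o(1)$ to $r^d$. The primes of norm above $Y$ contribute $\exp(O(dY^{-\eta}/\eta))=1+o(1)$ to the Euler product of $D$.

We have $\rho_\p\ge q^{-3/(4(q-1))}$ for every $q$. For $q=2,3$ this is a direct check. For $q\ge4$ it follows from $\frac34\log q>1$ and $1-1/q\ge e^{-1/(q-1)}$. Therefore
\begin{equation}\label{rP}
r\ge(1-o(1))\,P^{-3/4}.
\end{equation}

Let $m_2d$ and $m_3d$ be the numbers of prime factors of $\ff$ of norm $2$ and $3$. Then $0\le m_2,m_3\le1$ and $P\ge2^{m_2}3^{m_3/2}$. It follows that
\begin{equation}\label{gP}
g(P)\ge2^{m_2}(9/8)^{m_3}.
\end{equation}
This is clear if $P\le2$. If $P>2$, use $g(P)\ge1+m_2+\frac34m_3\ge(1+m_2)(1+m_3/8)$.

For $\p\mid\ff$, let $\tau_\p$ and $D_\p$ be the local factors of $\tau$ and $D$. If $q=2$, then $\tau_\p=4$ and $D_\p\le\frac32$. Otherwise $\tau_\p=2$ and $D_\p=1$. Direct evaluation gives the following upper bounds.
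\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{l|ccc}
&q=2&q=3&q\ge4\\\hline
q^{-1}\rho_\p^{-3}&2.048&9/8&1\\
q^{-1/2}\rho_\p^{-2}&1.82&1.3&1\\
\tau_\p\,q^{-1}\rho_\p^{-3}\,q^{-2/(q-1)}&2.048&1&1\\
D_\p\,q^{-1/2}\rho_\p^{-2}\,q^{-1/(q-1)}&\sqrt2&1&1
\end{array}
\]
For $q\ge5$, and so for $q>Y$, the last two rows hold without their final factor. For $\p\nmid\ff$, the local factor of $D$ is at most $q/(q-1)\le q^{1/(q-1)}$. Multiply over all primes, and use $f^d\ge\prod_{\p\mid\ff}q$ and \eqref{gP}. With $G=\max(g(P),1.13)$ we obtain
\begin{equation}\label{factors}
\begin{gathered}
\frac1{r^3f}\le1.024\,G,\qquad\frac1{r^2\sqrt f}\le1.3\,G,\\
\frac{\tau^{1/d}}{r^3fP^2}\le1.024\,G,\qquad\frac{D^{1/d}}{r^2\sqrt f\,P}\le(1+o(1))\sqrt G .
\end{gathered}
\end{equation}

\subsection*{Step 3: the errors tend to zero}
By Corollary~\ref{ZG} and \eqref{factors},
\[
E_1\lesssim\Big(\frac{5.6\cdot1.024}{2\pi\cdot0.98^2}\Big)^d\le0.96^d .
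\]
If $f\delta\ge d^{10}$, then $R\gg1$ and $\eta\le\frac14$ give $E_2\le(Cd^{-3/2}\log^2d)^d$. If $f\delta<d^{10}$, then $(f\delta)^{\eta d}\lesssim1$, and Corollary~\ref{ZG} and \eqref{factors} give
\[
E_2\lesssim\big(0.98^2\sqrt G\,\big)^{-d}\le\big(0.98^2\sqrt{1.13}\,\big)^{-d}\le0.98^d .
\]
So $E_1+E_2=o(1)$.

\subsection*{Step 4: the dual sum is subexponential}
By Lemma~\ref{dual}, Corollary~\ref{ZG} and \eqref{factors},
\[
\sum_\ell\Theta_\ell\lesssim\max_\ell\Theta_\ell+\Big(\frac{1.3}{2\cdot0.98^2}\Big)^d+\Big(\frac{2\pi\cdot1.024}{e^2\cdot0.98^3}\Big)^d
\le\max_\ell\Theta_\ell+0.68^d+0.93^d .
\]
We show that $\Theta_\ell\lesssim1$ for every line.

Suppose first that $P\le1.1$. Then \eqref{oneline} with $j=1$ gives $\Theta_\ell\lesssim(1.13\mu)^{-d}$. This is at most $1$ for large $d$ by \eqref{rP}, since $1.13\cdot0.98\cdot1.1^{-3/4}>1.03$.

Now suppose that $P>1.1$. Then $\mu P\ge1$ for large $d$ by \eqref{rP}, since $0.98\cdot1.1^{1/4}>1.003$. Using \eqref{upper}, the bound $H(\ell)\ge1$ and Lemma~\ref{idealcount}, we get
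\[
\Theta_\ell\lesssim\sum_{m\ge0}\frac{\Phi\big((4\pi y_m^2)^{-d}\big)}{(2\pi g(y_m))^d}.
\]
For $y_m\le2$, apply \eqref{mellin} with $s=(1+\eta)/2$. The $m$-th term is then $\lesssim y_m^{\eta d}$. These bounds form a geometric progression with sum $\ll2^{\eta d}/\eta\lesssim1$.

For $y_m>2$, apply \eqref{mellin} with $s=1/\log(4\pi y_m^2)$, and use $\Gamma(s)\le1/s$. The numerator is at most $(e\log(4\pi y_m^2))^d$. We have $e\log(4\pi y^2)\le2\pi(1+\log_2y)$ for $y\ge2$: this holds at $y=2$, and the right side grows faster. So each such term is at most $1$. There are at most $1+d\log P\ll d^2$ of them.

Hence $\sum_\ell\Theta_\ell\lesssim1$ in all cases.

\subsection*{Conclusion}
By Steps 3 and 4, inequality \eqref{key} gives
\[
(1-o(1))\,1.004^d\le C_\varepsilon e^{\varepsilon d}
\]
for every $\varepsilon>0$. Taking $\varepsilon=10^{-3}$ bounds $d$, and then \eqref{poly} bounds $\Delta$. All constants used are effective. This proves Theorem~\ref{main}. \qed

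\end{document}
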